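\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ot}{\otimes}
\newcommand{\tl}{\triangleleft}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QG}{\mathbb{G}}
\newcommand{\hQG}{\widehat{\mathbb{G}}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\Hil}{\mathsf{H}}
\newcommand{\Kil}{\mathsf{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
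\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\Lim}{Lim}

\begin{document}

\title[A normal subgroup theorem for quantum groups]{A normal subgroup theorem and character rigidity for quantum groups with Property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove quantum counterparts of the normal subgroup theorem of Margulis and of character rigidity for higher rank lattices. Let $G$ be a compact simple Lie group of rank at least two and let $0<q<1$. A dominant, dimension-preserving unitary tensor functor defined on $\Rep G_q$ is either an equivalence or has a fusion category as its target. Hence a unimodular discrete quantum group whose dual has this representation category has only finite proper quotients. If $G$ has trivial centre, every extremal trace of such a quantum group is either finite-dimensional or the Haar state. In particular, all proper closed quantum subgroups of the quantum automorphism group of the Higman--Sims graph are finite, and for all but countably many $q$ the subfactor standard invariants built from $G_q$ are maximal. The proofs combine Property (T) with a new factor theorem for the quantum flag manifold.
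\end{abstract}

\maketitle

\section*{Introduction}

Kazhdan introduced Property (T) in \cite{Ka} as a tool for studying lattices in simple Lie groups of higher rank. One of its deepest applications is the normal subgroup theorem of Margulis \cite{Ma}: every non-central normal subgroup of such a lattice has finite index. The proof has two halves. The quotient inherits Property (T) from the lattice. It is also amenable, by a \emph{factor theorem} describing the equivariant quotients of the flag manifold. An amenable discrete group with Property (T) is finite. Stuck and Zimmer \cite{SZ} later adapted this scheme to stabilisers of measure-preserving actions.

The theorem has an operator algebraic strengthening, known as \emph{character rigidity}. It was suggested by Connes and proved by Bekka \cite{Be} for $\mathrm{SL}_n(\mathbb Z)$ and by Peterson \cite{Pe} in general; see also Boutonnet and Houdayer \cite{BH}. It says that an extremal trace on a centre-free higher rank lattice is either finite-dimensional or regular. Thus the only $\mathrm{II}_1$ factor that such a lattice can generate is its own group factor.

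For quantum groups the first half of Margulis's argument is by now well understood. Property (T) was developed for discrete quantum groups by Fima \cite{Fi}. Daws, Skalski and Viselter \cite{DSV} related it to Kazhdan pairs, weak mixing, spectral gaps and invariant states, and their results were extended by Brannan and Kerr \cite{BK} and by Das, Daws and Salmi \cite{DDS}. Arano \cite{Ar1,Ar2} proved that the duals of the $q$-deformations $G_q$ of compact simple Lie groups of rank at least two have Central Property (T). Equivalently, the tensor category $\Rep G_q$ has Property (T) \cite{PV,NY2}. Further examples were found by Vaes and Valvekens \cite{VV}. Finally, a unimodular discrete quantum group is a lattice in its Drinfeld double, as observed by Brannan, Chirvasitu and Viselter \cite{BCV}, and the Drinfeld double of $G_q$ is a quantisation of the complex Lie group $G_\CC$. It is therefore natural to call a unimodular discrete quantum group $\QG$ with $\Rep\hQG\simeq\Rep G_q$ a \emph{quantum lattice of type $G$}. To our knowledge, the second half of Margulis's argument has had no quantum counterpart, and the quotients and traces of these objects have not been determined.

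This paper supplies the missing half. Let $G$ be compact and simple of rank at least two, and let $0<q<1$. Our first main result (Theorem \ref{thm:NST}) is that \emph{a dominant, dimension-preserving unitary tensor functor $\Rep G_q\to\cD$ is an equivalence unless $\cD$ has only finitely many simple objects}. It follows that every proper quotient of a quantum lattice of type $G$ is finite (Corollary \ref{cor:NST}). It also follows that a subfactor whose standard invariant properly contains one coming from $G_q$, with the same index, has finite depth (Corollary \ref{cor:subfactor}). In rank one the situation is the opposite, since every standard invariant contains the Temperley--Lieb one. Our second main result (Theorem \ref{thm:char}) is that \emph{if $G$ has trivial centre, then every extremal trace of a quantum lattice of type $G$ is finite-dimensional or equal to the Haar state}. The categorical theorem applies to every $q$. Quantum lattices exist only for special values of $q$, a notable example being the dual of the quantum automorphism group of the Higman--Sims graph.

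The overall strategy is that of Margulis. From Peterson \cite{Pe} and Boutonnet--Houdayer \cite{BH} we take the idea of forming weak limits along a singular direction of the Weyl chamber. The classical proofs move along this direction using elements of a split torus, which the quantum double does not have. We use highest weight vectors instead. Their role at the boundary is familiar from the computation of Poisson boundaries by Izumi, Neshveyev, Tuset and Tomatsu \cite{Iz,INT,To}, and from the categorical theory of Neshveyev and Yamashita \cite{NY3}, although we do not need the results of these papers. We also need a decay theorem of Howe--Moore type. For spherical coefficients such a theorem is due to Arano, de Laat and Wahl \cite{ALW}. We give a direct proof for arbitrary coefficients along the directions we use.

Here is the plan. Section \ref{sec:prelim} fixes notation and describes an induction procedure attached to a tensor functor. Section \ref{sec:hw} contains two estimates for highest weight vectors, and Section \ref{sec:HM} the decay theorem. These are combined in Section \ref{sec:factor} to prove the factor theorem, which is where the rank assumption enters. In Section \ref{sec:mass} we deduce from it a mass transport identity, our substitute for an invariant mean. The two main theorems are proved in Sections \ref{sec:NST} and \ref{sec:char}. The latter relies on the spectral gap theorem of \cite{DSV}.

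\section{Preliminaries}\label{sec:prelim}

Inner products are linear in the second variable. A vector $x$ of a Hilbert space is also regarded as an operator from $\CC$ to that space, with adjoint $x^*$. Rigid $\mathrm C^*$-tensor categories have simple unit $\one$ and are closed under subobjects and finite direct sums. We write $d(U)$ for the intrinsic dimension of $U$, and $r_U\colon\one\to U\ot\bar U$ for a standard solution of the conjugate equations, rescaled to be an isometry. Our reference for these notions and for $q$-deformations is \cite{NT}.

\subsection{The quantum groups $G_q$}
Unless stated otherwise, $G$ is a compact connected simple Lie group \emph{with trivial centre and of rank at least two}, and $0<q<1$. Let $T$ be a maximal torus and $Q$ the root lattice, which is here the character group of $T$. Let $Q_+$ be the monoid generated by the simple roots, $P_+$ the set of dominant elements of $Q$, and $\rho$ the half-sum of the positive roots. We put $\cC=\Rep G_q$. Its objects are finite-dimensional $Q$-graded Hilbert spaces with an action of the generators $E_\alpha,F_\alpha,K_\alpha$, where $\alpha$ runs through the simple roots. The element $K_\alpha$ acts on the weight $\nu$ by $q^{(\nu,\alpha)}$, and
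\[
\Delta(E_\alpha)=E_\alpha\ot1+K_\alpha\ot E_\alpha,\qquad
\Delta(F_\alpha)=F_\alpha\ot K_\alpha^{-1}+1\ot F_\alpha,\qquad E_\alpha^*=F_\alpha K_\alpha .
\]
The fusion rules of $\cC$ are those of $G$. We write $U_\alpha$ for the algebra generated by $E_\alpha,F_\alpha,K_\alpha^{\pm1}$.

A \emph{representation} is a Hilbert direct sum of objects of $\cC$, and an \emph{intertwiner} is a bounded $G_q$-equivariant operator. A vector is \emph{finite} if it lies in a finite-dimensional subrepresentation. For $\lambda\in P_+$ let $V_\lambda$ be the irreducible module with unit highest weight vector $v_\lambda$. Its conjugate $\bar V_\lambda$ has a unit lowest weight vector $\bar v_\lambda$ of weight $-\lambda$. The projection onto the $V_\lambda$-isotypic component of a representation is denoted $P_\lambda$, and $P_S=\sum_{\lambda\in S}P_\lambda$.

For $V=V_\lambda$ we have, in suitable orthonormal weight bases with $e_0=v_\lambda$ and $\bar e_0=\bar v_\lambda$,
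\begin{equation}\label{eq:r}
r_V=\sum_i\gamma_i\,e_i\ot\bar e_i,\qquad \gamma_i=d(V)^{-1/2}q^{-(\rho,\wt e_i)} .
\end{equation}
The Weyl dimension formula gives a bound independent of $\lambda$:
\begin{equation}\label{eq:gamma}
\gamma_0\ge\gamma:=\prod_{\beta>0}\bigl(1-q^{2(\rho,\beta)}\bigr)^{1/2}>0 .
\end{equation}
The relation $[E_\alpha,F_\alpha]=(K_\alpha-K_\alpha^{-1})/(q_\alpha-q_\alpha^{-1})$, with $q_\alpha=q^{(\alpha,\alpha)/2}$, shows that
\begin{equation}\label{eq:bdd}
\sup_\lambda\|E_\alpha^*v_\lambda\|<\infty,\qquad \sup_\lambda\|F_\alpha^*\bar v_\lambda\|<\infty .
\end{equation}
Since the Weyl group acts irreducibly, a representation on which one of the $K_\alpha$ acts trivially has only the weight zero, and so is a multiple of $\one$.

\subsection{Half-braidings and Property (T)}\label{sub:T}
Let $\cD$ be a rigid $\mathrm C^*$-tensor category and $Z$ an ind-object, that is, a Hilbert direct sum of objects of $\cD$. A \emph{half-braiding} on $Z$ is a natural family of unitaries $\sigma_U\colon U\ot Z\to Z\ot U$ with $\sigma_{U\ot U'}=(\sigma_U\ot1)(1\ot\sigma_{U'})$. It defines a $*$-representation of the fusion algebra on the Hilbert space $\cD(\one,Z)$, by
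\begin{equation}\label{eq:fusion}
[U]\zeta=d(U)(1_Z\ot r_U^*)(\sigma_U\ot1_{\bar U})(1_U\ot\zeta\ot1_{\bar U})r_U\qquad(U\text{ simple}).
\end{equation}
The regular representation on $\ell^2(\Irr\cD)$ arises in this way from a half-braiding on $Z_{\rm reg}=\bigoplus_{U\in\Irr\cD}U\ot\bar U$; see \cite{NY2}.

The category has \emph{Property (T)} if the following holds for each representation \eqref{eq:fusion}: whenever there are unit vectors $\zeta_i$ with $\|[U]\zeta_i-d(U)\zeta_i\|\to0$ for all $U$, there is $\zeta\neq0$ with $[U]\zeta=d(U)\zeta$ for all $U$. We use the following known results.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} The category $\cC$ has Property (T). This is proved in \cite{Ar2} for the simply connected cover of $G$. The translation into categorical terms, and the passage to the degree zero part of a grading by a finite group, are in \cite{PV,NY2}.
\item\label{T2} If $\QG$ is a unimodular discrete quantum group and $\Rep\hQG$ has Property (T), then so does $\QG$ \cite{Ar1,PV}.
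\item\label{T3} If a discrete quantum group with Property (T) acts on a von Neumann algebra, then every invariant state is a weak$^*$ limit of normal invariant states. This follows from \cite[Theorem 7.4]{DSV} (numbering of the arXiv version), as every such action has spectral gap.
\end{enumerate}

A half-braiding for $\cC$ is a representation $\Hil$ with unitary intertwiners $c_U\colon U\ot\Hil\to\Hil\ot U$. This is the same as a unitary representation of the Drinfeld double of $G_q$.

\begin{defn}
A vector $b\in\Hil$ is \emph{fixed} if it is $G_q$-invariant and $c_U(x\ot b)=b\ot x$ for all $U\in\cC$ and $x\in U$. A \emph{pointed half-braiding} is a triple $(\Hil,c,\xi)$ in which $\xi$ is a unit vector spanning the space of fixed vectors.
\end{defn}

Let $(\Hil,c,\xi)$ be pointed. The subspace $\xi^\perp$ inherits a half-braiding. For $X,X',U\in\cC$ and a bounded operator $t\colon X\ot\Hil\to X'\ot\Hil$ we define
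\begin{align*}
t\tl U&=(1_{X'}\ot c_U^*)(t\ot1_U)(1_X\ot c_U)\colon X\ot U\ot\Hil\to X'\ot U\ot\Hil,\\
\psi(t)&=(1_{X'}\ot\xi^*)\,t\,(1_X\ot\xi)\colon X\to X' .
\end{align*}
The operation $t\mapsto t\tl U$ respects products and adjoints, and it commutes with $t\mapsto1_V\ot t$. Moreover $(t\tl U)\tl U'=t\tl(U\ot U')$ and $\psi(t\tl U)=\psi(t)\ot1_U$. A morphism $f$ of $\cC$ is identified with $f\ot1_\Hil$.

\subsection{Induction}\label{sub:ind}
A unitary tensor functor $\Phi\colon\cC\to\cD$ between rigid $\mathrm C^*$-tensor categories is \emph{dimension-preserving} if $d(\Phi X)=d(X)$ for all $X$. It is \emph{dominant} if every object of $\cD$ is a subobject of some $\Phi X$. We treat such functors as strict. The following construction is a Hilbert space version of the one in \cite{NY1}.

Let $\Phi$ be dimension-preserving. It maps standard solutions to standard solutions, so it respects left and right partial traces. Let $\Theta\colon\cD(\Phi X,\Phi X')\to\cC(X,X')$ be the orthogonal projection with respect to the categorical trace. It is a $\cC$-bimodule map. Taking partial traces shows that
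\begin{equation}\label{eq:Theta}
\Theta(1_V\ot S)=1_V\ot\Theta(S),\qquad\Theta(S\ot1_V)=\Theta(S)\ot1_V .
\end{equation}
For an ind-object $Z$ of $\cD$ we define the representation
\[
\Ind Z=\bigoplus_{\lambda\in P_+}V_\lambda\ot\cD(\Phi V_\lambda,Z),
\]
where the multiplicity spaces carry the inner product $\Theta(S^*S')$. For each $X\in\cC$ there is then a natural bijection $S\mapsto\hat S$ from $\cD(\Phi X,Z)$ onto the intertwiners $X\to\Ind Z$, and $\hat S^*\hat S'=\Theta(S^*S')$. In particular the $G_q$-invariant vectors of $\Ind Z$ form the space $\cD(\one,Z)$. Composition of morphisms makes $\Ind$ a $*$-functor.

By \eqref{eq:Theta}, the formulas $1_V\ot\hat S\mapsto\widehat{1_V\ot S}$ and $\hat S\ot1_V\mapsto\widehat{S\ot1_V}$ define isometries, which are onto by Frobenius reciprocity. This gives natural and associative unitary identifications
\[
\Ind(\Phi V\ot Z)=V\ot\Ind Z,\qquad\Ind(Z\ot\Phi V)=(\Ind Z)\ot V .
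\]
Suppose that $\sigma_V\colon\Phi V\ot Z\to Z\ot\Phi V$ are unitaries, natural and multiplicative in $V\in\cC$. Then $c_V=\Ind\sigma_V$ is a half-braiding on $\Ind Z$. For $f\colon\Phi X\ot Z\to\Phi X'\ot Z$ we have
\begin{equation}\label{eq:indtl}
(\Ind f)\tl U=\Ind\bigl((1\ot\sigma_U^*)(f\ot1)(1\ot\sigma_U)\bigr).
\end{equation}
If $\sigma$ is the restriction of a half-braiding for $\cD$, then the operator \eqref{eq:fusion} defined by $c$ and $V$ is the one defined by $\sigma$ and $\Phi V$.

\section{Highest weight asymptotics}\label{sec:hw}

This section collects two estimates which reflect the assumption $q<1$. The first is of a well-known type; we include the short proof. Put $C(\kappa)=(\kappa,\kappa+2\rho)$.

\begin{lem}\label{lem:hw}
Let $\lambda,\mu\in P_+$ and let $x\in V_\mu$ be a unit vector of weight $\nu$. Then $P_{\lambda+\nu'}(v_\lambda\ot x)=0$ unless $\nu'$ is a weight of $V_\mu$ with $\nu'-\nu\in Q_+$, and
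\[
\|P_{\lambda+\nu'}(v_\lambda\ot x)\|\le q^{(\lambda,\nu'-\nu)+(C(\nu')-C(\mu))/2}.
\]
\end{lem}

\begin{proof}
The first statement is standard. One of the two braidings $\varsigma\colon V_\lambda\ot V_\mu\to V_\mu\ot V_\lambda$ given by the $R$-matrix satisfies $\varsigma(v_\lambda\ot x)=q^{-(\lambda,\nu)}x\ot v_\lambda$. For this braiding, $\varsigma^*\varsigma$ acts on the $V_\kappa$-isotypic component as the scalar $q^{C(\lambda)+C(\mu)-C(\kappa)}$ \cite[Section 2.6]{NT}. Hence
\[
\sum_\kappa q^{C(\lambda)+C(\mu)-C(\kappa)}\|P_\kappa(v_\lambda\ot x)\|^2=q^{-2(\lambda,\nu)} .
\]
Keep only the term $\kappa=\lambda+\nu'$, and use $C(\lambda+\nu')=C(\lambda)+C(\nu')+2(\lambda,\nu')$.
\end{proof}

Given a simple root $\alpha$, a \emph{singular weight for $\alpha$} is an element $\omega\in P_+$ with $(\omega,\alpha)=0$ and $(\omega,\beta)>0$ for all other simple roots $\beta$. Singular weights exist, and they are non-zero because the rank is at least two. Once $\omega$ is fixed we write
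\[
Y_n=V_{n\omega},\qquad v_n=v_{n\omega},\qquad\bar v_n=\bar v_{n\omega}.
\]
The vectors $v_n$ and $\bar v_n$ are $U_\alpha$-invariant.

\begin{lem}\label{lem:tight}
Let $\omega$ be singular for $\alpha$, let $x\in X\in\cC$ and let $\e>0$. There is a finite set $S\subset P_+$ such that, for all large $n$,
\[
\|(1-P_S)(v_n\ot x\ot\bar v_n)\|\le\e .
\]
\end{lem}

\begin{proof}
By linearity we may assume that $X$ is irreducible and that $x=F_\alpha^jx_+$, where $x_+$ is a unit vector of some weight $\mu$ with $E_\alpha x_+=0$. Then $v_n\ot x\ot\bar v_n=F_\alpha^j(v_n\ot x_+\ot\bar v_n)$. The operator $F_\alpha^j$ commutes with $P_S$. On vectors of weight $\mu$ killed by $E_\alpha$, it multiplies norms by a constant depending only on $\mu$ and $j$. So we may take $x=x_+$.

Consider the components $P_{n\omega+\nu'}(v_n\ot x)$. By Lemma \ref{lem:hw} they tend to zero unless $\nu'=\mu+l\alpha$ with $l\ge0$. In that case the component has the form $F_\alpha^lh$ for a highest weight vector $h$. It is also killed by $E_\alpha$, so it vanishes if $l>0$. Thus, up to an error tending to zero, $v_n\ot x$ is the image of $v_{n\omega+\mu}$ under a contractive intertwiner. It therefore suffices to prove the assertion for the vectors $v_{n\omega+\mu}\ot\bar v_n$.

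Since $(\mu,\alpha)\ge0$, the weight $k_0\omega+\mu$ is dominant for some $k_0$. Let $k>k_0$ and $n=k+m$. Consider the coisometric intertwiners
\[
J\colon V_{k\omega+\mu}\ot Y_m\to V_{n\omega+\mu},\qquad J'\colon\bar Y_m\ot\bar Y_k\to\bar Y_n
\]
that send $v_{k\omega+\mu}\ot v_m$ to $v_{n\omega+\mu}$ and $\bar v_m\ot\bar v_k$ to $\bar v_n$. Write $r_{Y_m}$ as in \eqref{eq:r}. Then
\[
w:=(J\ot J')(v_{k\omega+\mu}\ot r_{Y_m}\ot\bar v_k)
=\gamma_0\,v_{n\omega+\mu}\ot\bar v_n+\sum_{i\ne0}\gamma_i\,J(v_{k\omega+\mu}\ot e_i)\ot J'(\bar e_i\ot\bar v_k).
\]
For $i\neq0$ the element $m\omega-\wt e_i\in Q_+$ is not a multiple of $\alpha$, because $F_\alpha v_m=0$. Put $\delta=\min_{\beta\ne\alpha}(\omega,\beta)>0$. Lemma \ref{lem:hw}, applied to the top component, gives
\[
\|J(v_{k\omega+\mu}\ot e_i)\|\le q^{(k\omega+\mu,\,m\omega-\wt e_i)}\le q^{(k-k_0)\delta}.
\]
The vectors $\bar e_i$ are orthonormal, $J'$ is a contraction and $\sum_i\gamma_i^2=1$. So the sum over $i\neq0$ has norm at most $q^{(k-k_0)\delta}$.

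Let $S$ be the set of highest weights occurring in $V_{k\omega+\mu}\ot\bar Y_k$. As $r_{Y_m}$ is invariant, $P_Sw=w$. By \eqref{eq:gamma},
\[
\|(1-P_S)(v_{n\omega+\mu}\ot\bar v_n)\|\le\gamma^{-1}q^{(k-k_0)\delta}\qquad(n\ge k),
\]
and it remains to choose $k$ large.
\end{proof}

\section{Decay of coefficients}\label{sec:HM}

We now show that the coefficients of a half-braiding without fixed vectors tend to zero along singular directions. Throughout this section $(\Hil,c)$ is a half-braiding for $\cC$ with no non-zero fixed vector, $\omega$ is singular for $\alpha$, and $V=Y_1$, $v=v_1$, $\bar v=\bar v_1$.

The role of an element of the split torus is played by the contraction
\[
a=(1\ot v^*)\,c_V\,(v\ot1)\in\B(\Hil).
\]
Naturality of $c$ with respect to $r_V$ gives $(1\ot c_{\bar V})(r_V\ot b)=(c_V^*\ot1)(b\ot r_V)$. Applying $v^*\ot1\ot\bar v^*$ and taking adjoints, we obtain $a=(\bar v^*\ot1)c_{\bar V}^*(1\ot\bar v)$. We may view $Y_n$ inside $V^{\ot n}$ with $v_n=v^{\ot n}$, and likewise for the conjugates. Hence
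\begin{equation}\label{eq:an}
a^n=(1\ot v_n^*)\,c_{Y_n}(v_n\ot1)=(\bar v_n^*\ot1)\,c_{\bar Y_n}^*(1\ot\bar v_n).
\end{equation}

\begin{lem}\label{lem:mautner}
The sequence $(a^n)$ converges weakly to zero.
\end{lem}

\begin{proof}
Let $A$ be a weak cluster point of $(a^n)$. Let $\Hil_u$ be the largest reducing subspace on which $a$ is unitary. The powers of a completely non-unitary contraction tend weakly to zero \cite{Fo}, so $A$ vanishes on $\Hil_u^\perp$, and $A\Hil\subset\Hil_u$. For $b\in\Hil_u$ we have $\|a^nb\|=\|b\|$, so \eqref{eq:an} and unitarity of $c$ give
\begin{equation}\label{eq:exact}
c_{Y_n}(v_n\ot b)=a^nb\ot v_n,\qquad c_{\bar Y_n}^*(b\ot\bar v_n)=\bar v_n\ot a^nb .
\end{equation}

Fix a simple root $\beta\ne\alpha$ and a finite vector $y\in\Hil$. Put
\[
\zeta_n=c_{Y_n}^*E_\beta^*(y\ot v_n)=c_{Y_n}^*\bigl(E_\beta^*y\ot v_n+K_\beta y\ot E_\beta^*v_n\bigr).
\]
This sequence is bounded, by \eqref{eq:bdd}. For a finite vector $b$ we have $E_\beta(v_n\ot b)=q^{n(\omega,\beta)}v_n\ot E_\beta b$. As $c_{Y_n}$ is an intertwiner,
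\[
\la\zeta_n,v_n\ot b\ra=q^{n(\omega,\beta)}\la c_{Y_n}^*(y\ot v_n),v_n\ot E_\beta b\ra\longrightarrow0 .
\]
By boundedness, $\la\zeta_n,v_n\ot b\ra\to0$ for every $b\in\Hil$. If $b\in\Hil_u$, this inner product equals $\la E_\beta^*y,a^nb\ra$, by \eqref{eq:exact} and because $E_\beta^*v_n\perp v_n$. Hence $\la E_\beta^*y,Ab\ra=0$ for all $b\in\Hil$.

Next put
\[
\zeta_n'=c_{\bar Y_n}F_\beta^*(\bar v_n\ot y)=c_{\bar Y_n}\bigl(F_\beta^*\bar v_n\ot K_\beta^{-1}y+\bar v_n\ot F_\beta^*y\bigr).
\]
This sequence is also bounded, and $F_\beta(b\ot\bar v_n)=q^{n(\omega,\beta)}F_\beta b\ot\bar v_n$ for finite $b$. The same argument, now with the second identity in \eqref{eq:exact}, gives $\la F_\beta^*y,Ab\ra=0$ for all $b$.

Thus, for each $\kappa\in P_+$, the closure of the range of $P_\kappa A$ is annihilated by $E_\beta$ and $F_\beta$ for all $\beta\ne\alpha$. It is also stable under $T$ and $U_\alpha$, because $a$, and hence $P_\kappa A$, commutes with these. So it is a subrepresentation on which $K_\beta=1$, and it is zero unless $\kappa=0$. We conclude that $A\Hil$ consists of $G_q$-invariant vectors.

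Let $b\in A\Hil$. Then $ab\in A\Hil$ as well, so the map $x\mapsto c_V(x\ot b)-ab\ot x$ is an intertwiner on $V$. It kills $v$ by \eqref{eq:exact}, so it is zero. Iterating, we get
\[
c_U(x\ot b)=a^nb\ot x\qquad\text{whenever }x\in U\subset V^{\ot n}.
\]
Since $G$ has trivial centre, $V$ is a faithful $G$-module with a non-zero weight space of weight $0$. Hence every irreducible module occurs in some $V^{\ot n}$, and $V_\lambda\subset V_\lambda\ot V$ for all sufficiently regular $\lambda$. Such a $V_\lambda$ occurs in two consecutive tensor powers of $V$, which gives $a^nb=a^{n+1}b$ for some $n$. As $b\in\Hil_u$, it follows that $ab=b$. So $b$ is fixed, and therefore $b=0$.
\end{proof}

\begin{prop}\label{prop:HM}
For all $b,b'\in\Hil$ the operators $(1\ot b'^*)\,c_{\bar Y_n}^*(b\ot1)\in\B(\bar Y_n)$ tend to zero in norm.
\end{prop}

\begin{proof}
We may assume that $b\in W$ and $b'\in W'$ for irreducible subrepresentations $W,W'\subset\Hil$. Let $p$ be the projection onto $W'$ and consider the intertwiners
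\[
T_n=(1\ot p)\,c_{\bar Y_n}^*\colon W\ot\bar Y_n\to\bar Y_n\ot W' .
\]
The partial trace of $T_n^*T_n$ over $W$ is a scalar, by Schur's lemma. So there are a weight basis $(b_j)$ of $W$ and numbers $s_j>0$, independent of $n$, such that $\sum_js_j\|T_n(b_j\ot y)\|^2$ takes the same value for all unit vectors $y\in\bar Y_n$. It is therefore enough to show that $T_n(b\ot\bar v_n)\to0$ for each weight vector $b\in W$.

Put $\chi_n=c^*_{\bar V^{\ot n}}(b\ot\bar v^{\ot n})\in\bar V^{\ot n}\ot\Hil$, so that
\[
T_n(b\ot\bar v_n)=(1\ot p)\chi_n,\qquad\chi_{n+1}=(1\ot c_{\bar V}^*)(\chi_n\ot\bar v).
\]
For $l\le n$ let $N_l$ be the operator on $\bar V^{\ot n}$ which counts how many of the first $l$ factors lie in $\bar v^\perp$. These operators commute, and we write $[\,\cdots]$ for their joint spectral projections. Comparing weights, we find $k\ge0$ such that $(1\ot p)\chi_n=[N_n\le k](1\ot p)\chi_n$ for all $n$.

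Let $\theta_m(n)=\|[N_n\le m]\chi_n\|^2$. For $l\le n$, the vector $\chi_n$ is obtained from $\chi_l$ by an isometry that does not act on the first $l$ factors. Hence $\|[N_l\le m]\chi_n\|^2=\theta_m(l)$, and $\theta_m$ is non-increasing. Moreover
\[
\|[N_l<N_n\le k]\chi_n\|^2\le\sum_{m<k}\|[N_l\le m<N_n]\chi_n\|^2=\sum_{m<k}\bigl(\theta_m(l)-\theta_m(n)\bigr).
\]
Each $\theta_m$ converges, so the right-hand side is small for large $l$, uniformly in $n\ge l$. On the other hand,
\[
\|(1\ot p)[N_l=N_n]\chi_n\|=\|(1\ot pa^{n-l})\chi_l\| .
\]
For fixed $l$ this tends to zero as $n\to\infty$, by Lemma \ref{lem:mautner} and because $p$ has finite rank. Hence $(1\ot p)\chi_n\to0$.
\end{proof}

\section{A factor theorem}\label{sec:factor}

Let $(\Hil,c,\xi)$ be a pointed half-braiding. The $T$-equivariant operators $X\ot\Hil\to X'\ot\Hil$ should be thought of as $\B(\Hil)$-valued functions on the quantum flag manifold $G_q/T$, and the intertwiners as the constant ones. In this section we show that an invariant space of such functions with a non-constant expectation contains a non-constant function which acts as a scalar on $\xi$.

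\begin{defn}
A \emph{boundary system} is a family of weak$^*$-closed subspaces $\cN(X,X')$, for $X,X'\in\cC$, of $T$-equivariant operators $X\ot\Hil\to X'\ot\Hil$. It is required to be stable under composition with morphisms of $\cC$, and under the operations $t\mapsto1_U\ot t$ and $t\mapsto t\tl U$ for $U\in\cC$.
\end{defn}

If $t\in\cN(\one,X)$, we regard $\psi(t)$ as a vector in $X$. It has weight zero.

\begin{thm}\label{thm:factor}
Let $\cN$ be a boundary system. Suppose that the vector $\psi(t)$ is not $G_q$-invariant for some $t\in\cN(\one,X)$. Then there are a non-trivial irreducible $X'$, a non-zero vector $x\in X'$ of weight zero and an operator $t'\in\cN(\one,X')$ such that
\begin{equation}\label{eq:scalar}
t'\xi=x\ot\xi,\qquad t'^*(y\ot\xi)=\la x,y\ra\xi\quad(y\in X').
\end{equation}
\end{thm}

\begin{proof}
The vector $x_0=\psi(t)$ has weight zero and is not invariant, so $E_\alpha x_0\neq0$ for some simple root $\alpha$. Let $x_1\ne0$ be the component of $x_0$ orthogonal to the $U_\alpha$-invariant vectors. Choose $\omega$ singular for $\alpha$ and define
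\[
t_n=(1_{Y_n}\ot t\tl\bar Y_n)\,r_{Y_n}\in\cN(\one,Y_n\ot X\ot\bar Y_n).
\]
Then $\|t_n\|\le\|t\|$, and in the notation of \eqref{eq:r} we have $\psi(t_n)=\sum_i\gamma_i\,e_i\ot x_0\ot\bar e_i$.

We first show that $\psi(t_n)$ keeps a component in a fixed non-trivial irreducible module. The vector $y_n=v_n\ot x_1\ot\bar v_n$ is orthogonal to all $U_\alpha$-invariant vectors, so $P_0y_n=0$. By \eqref{eq:gamma},
\[
\la y_n,\psi(t_n)\ra=\gamma_0\|x_1\|^2\ge\gamma\|x_1\|^2 .
\]
Lemma \ref{lem:tight} now provides a finite set $S\subset P_+\setminus\{0\}$ with $\liminf_n\|P_S\psi(t_n)\|>0$. Passing to a subsequence, we find a non-trivial irreducible $X'$ such that the $X'$-isotypic component of $\psi(t_n)$ has norm at least some $\delta>0$. By the Schmidt decomposition there are isometric intertwiners $j_n\colon X'\to Y_n\ot X\ot\bar Y_n$ with
\[
\|j_n^*\psi(t_n)\|\ge\delta(\dim X')^{-1/2}.
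\]
Let $t'\in\cN(\one,X')$ be a weak$^*$ cluster point of the bounded sequence $(j_n^*t_n)$, and put $x=\psi(t')$. As $X'$ is finite-dimensional, $x\ne0$.

It remains to prove \eqref{eq:scalar}. Fix $b'\perp\xi$, and for $b\in\Hil$ put
\[
D_n(b)=(1\ot b'^*)\,c_{\bar Y_n}^*(b\ot1)\in\B(\bar Y_n).
\]
We have $D_n(\xi)=0$. So Proposition \ref{prop:HM}, applied to $\xi^\perp$, shows that $\|D_n(b)\|\to0$ for every $b$. Let $(f_k)$ be an orthonormal basis of $X$, and write $t\xi=\sum_kf_k\ot b_k$ and $t^*(f_k\ot\xi)=b_k'$. Since $\xi$ is fixed,
\begin{align*}
(1\ot b'^*)\,t_n\,\xi&=\sum_k\bigl(1_{Y_n}\ot f_k\ot D_n(b_k)\bigr)r_{Y_n},\\
b'^*\,t_n^*\,(1\ot\xi)&=\sum_kr_{Y_n}^*\bigl(1_{Y_n}\ot f_k^*\ot D_n(b_k')\bigr).
\end{align*}
Both expressions tend to zero in norm. Hence $t'\xi\in X'\ot\xi$ and $t'^*(X'\ot\xi)\subset\CC\xi$, which gives \eqref{eq:scalar}.
\end{proof}

\section{Boundary values and mass transport}\label{sec:mass}

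Here we turn the factor theorem into an amenability statement, in a form that covers both of our applications. We keep a pointed half-braiding $(\Hil,c,\xi)$. We also fix two families $\cA(V,V')$ and $\cB(V,V')$, for $V,V'\in\cC$, of intertwiners $V\ot\Hil\to V'\ot\Hil$. We assume that $\cA$ is stable under $S\mapsto S\tl U$, and that $\cB$ is stable under $S\mapsto1_U\ot S$ and under adjoints.

Let $\cN(X,X')$ be the space of $T$-equivariant operators $t\colon X\ot\Hil\to X'\ot\Hil$ such that
\begin{align}
(1_{V'}\ot t)(S\tl X)&=(S\tl X')(1_V\ot t)&&\text{for all }S\in\cA(V,V'),\label{eq:L}\\
(t\tl V')(1_X\ot S)&=(1_{X'}\ot S)(t\tl V)&&\text{for all }S\in\cB(V,V').\label{eq:R}
\end{align}

\begin{lem}
The family $\cN$ is a boundary system.
\end{lem}

\begin{proof}
The conditions are weak$^*$-closed and are preserved by composition. Morphisms of $\cC$ satisfy them, by naturality of $c$. Let $t\in\cN(X,X')$. For $1_U\ot t$, condition \eqref{eq:L} is condition \eqref{eq:L} for $t$ and $S\tl U$, while \eqref{eq:R} is obtained by tensoring with $1_U$ on the left. For $t\tl U$, condition \eqref{eq:L} is obtained by applying $\tl\,U$, while \eqref{eq:R} is condition \eqref{eq:R} for $t$ and $1_U\ot S$.
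\end{proof}

Define two closed subspaces of $\Hil$:
\begin{align*}
\Hil_\cA&=\overline{\operatorname{span}}\,\{(w^*\ot1)s\xi:\ W\in\cC,\ w\in W,\ s\in\cA(\one,W)\},\\
\Hil_\cB&=\overline{\operatorname{span}}\,\{(1\ot w^*)c_Ws\xi:\ W\in\cC,\ w\in W,\ s\in\cB(\one,W)\}.
\end{align*}
They are subrepresentations, because the vectors $s\xi$ are $G_q$-invariant. Let $p$ be the projection onto $\Hil_\cB$.

\begin{defn}
The pair $(\cA,\cB)$ is \emph{non-free} if $c_U(1\ot p)=(p\ot1)c_U$ for all $U\in\cC$ and $G_q$ acts non-trivially on $p\Hil_\cA$.
\end{defn}

\begin{prop}\label{prop:rigid}
Suppose that $(\cA,\cB)$ is non-free. Then $\psi(t)$ is a scalar for every irreducible $Y\in\cC$ and every $t\in\cN(Y,Y)$.
\end{prop}

\begin{proof}
Suppose not. Then $\psi\bigl((t\tl\bar Y)r_Y\bigr)=(\psi(t)\ot1)r_Y$ is not a multiple of $r_Y$, so it is not invariant. Theorem \ref{thm:factor} gives $X'$, $x$ and $t'$ satisfying \eqref{eq:scalar}.

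Let $s\in\cA(\one,W)$. Applying \eqref{eq:L} to $\xi$ gives
\[
(1_W\ot t')s\xi=(s\tl X')(x\ot\xi)=(1_W\ot c_{X'}^*)(s\xi\ot x).
\]
Hence $t'b=c_{X'}^*(b\ot x)$ for all $b\in\Hil_\cA$. Now let $s\in\cB(\one,W)$. The adjoint of \eqref{eq:R} for $S=s^*$ reads $(t'^*\tl W)(1_{X'}\ot s)=st'^*$. Applying it to $y\ot\xi$ gives
\[
(t'^*\ot1_W)(y\ot c_Ws\xi)=\la x,y\ra\,c_Ws\xi .
\]
Hence $t'^*(y\ot b')=\la x,y\ra b'$ for all $b'\in\Hil_\cB$. Comparing the two formulas, we get
\[
\la y\ot b',c_{X'}^*(b\ot x)\ra=\la y\ot b',x\ot b\ra\qquad(y\in X',\ b'\in\Hil_\cB,\ b\in\Hil_\cA).
\]
As $p$ commutes with $c$, this means that
\begin{equation}\label{eq:transparent}
c_{X'}(x\ot b)=b\ot x
\end{equation}
for all $b\in p\Hil_\cA$, and hence for all $b$ in the closure $\Kil$ of this space. Note that $\Kil$ is a subrepresentation.

Choose a simple root $\alpha$ with $E_\alpha x\neq0$, and let $b\in\Kil$ be a finite weight vector. Applying $E_\alpha$ to \eqref{eq:transparent} and using $K_\alpha x=x$, we obtain
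\[
c_{X'}(E_\alpha x\ot b)+c_{X'}(x\ot E_\alpha b)=E_\alpha b\ot x+K_\alpha b\ot E_\alpha x .
\]
By \eqref{eq:transparent} for $E_\alpha b$, this reduces to $c_{X'}(E_\alpha x\ot b)=K_\alpha b\ot E_\alpha x$. Since $c_{X'}$ is unitary, $\|K_\alpha b\|=\|b\|$. As $q\ne1$, it follows that $K_\alpha=1$ on $\Kil$. So $G_q$ acts trivially on $\Kil$, contrary to the assumption.
\end{proof}

We now produce elements of $\cN$ as boundary values. A \emph{field} from $X$ to $X'$ is a uniformly bounded family of intertwiners
\[
\eta_V\colon V\ot X\ot\Hil\to V\ot X'\ot\Hil\qquad(V\in\cC),
\]
natural in $V$. It is \emph{compatible} if each $\eta_V$ satisfies \eqref{eq:R}, with $V\ot X$ and $V\ot X'$ in place of $X$ and $X'$, and if
\begin{equation}\label{eq:compat}
\eta_{V\ot W'}(1_V\ot S\tl X)=(1_V\ot S\tl X')\,\eta_{V\ot W}\qquad(S\in\cA(W,W')).
\end{equation}

Take a F{\o}lner sequence of the group $Q$ which consists of subsets of $P_+$ and on which $\min_\alpha(\lambda,\alpha)$ tends to infinity. Let $\Lim$ be a weak$^*$ cluster point of the corresponding averages. This mean is invariant under translations by $Q$. It vanishes on bounded functions that tend to zero as $\min_\alpha(\lambda,\alpha)\to\infty$. The \emph{boundary value} of a field is the $T$-equivariant operator
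\[
m(\eta)=\Lim_\lambda\,(v_\lambda^*\ot1)\,\eta_{V_\lambda}(v_\lambda\ot1)\colon X\ot\Hil\to X'\ot\Hil,
\]
where the mean is applied in the weak$^*$ sense. Clearly $m$ commutes with $\tl\,U$, and with composition by constant fields $(1_V\ot S)_V$.

\begin{lem}\label{lem:bv}
For a field $\eta$ and $U\in\cC$, the field $(\eta_{V\ot U})_V$ has boundary value $1_U\ot m(\eta)$. If $\eta$ is compatible, then $m(\eta)\in\cN(X,X')$.
\end{lem}

\begin{proof}
Write $t_\lambda=(v_\lambda^*\ot1)\eta_{V_\lambda}(v_\lambda\ot1)$. Let $y,y'\in U$ have weights $\nu,\nu'$. By Lemma \ref{lem:hw}, the vector $v_\lambda\ot y$ differs from the highest weight vector $P_{\lambda+\nu}(v_\lambda\ot y)$ by $o(1)$ as $\min_\alpha(\lambda,\alpha)\to\infty$, and similarly for $y'$. By naturality, $\eta_{V_\lambda\ot U}$ acts on the $V_\kappa$-isotypic component of $V_\lambda\ot U$ as a multiple of $\eta_{V_\kappa}$. Therefore
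\[
\bigl((v_\lambda\ot y')^*\ot1\bigr)\,\eta_{V_\lambda\ot U}\,\bigl((v_\lambda\ot y)\ot1\bigr)=\la y',y\ra\,t_{\lambda+\nu}+o(1)
\]
in norm. The first assertion follows from the invariance of $\Lim$.

If $\eta$ is compatible, applying $m$ to \eqref{eq:compat} now gives \eqref{eq:L} for $m(\eta)$. Condition \eqref{eq:R} passes from $\eta_{V_\lambda}$ to $t_\lambda$, and then to $m(\eta)$.
\end{proof}

For a field $\eta$ from $\one$ to $\one$ put $\Psi(\eta)=\la\xi,m(\eta)\xi\ra$. This is a state on the $\mathrm C^*$-algebra of such fields. A field $\eta$ from an irreducible object $Y$ to itself gives rise to two fields from $\one$ to $\one$:
\[
\eta^{\to}_V=(1_V\ot r_Y^*)(\eta_V\tl\bar Y)(1_V\ot r_Y),\qquad
\eta^{\leftarrow}_V=(1_V\ot r_{\bar Y}^*)\,\eta_{V\ot\bar Y}\,(1_V\ot r_{\bar Y}).
\]
For a group, $\eta$ would be a function on the edges of a Cayley graph, and these would be its values on the outgoing and on the incoming edge at a vertex.

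\begin{thm}\label{thm:mass}
Suppose that $(\cA,\cB)$ is non-free. Then $\Psi(\eta^\to)=\Psi(\eta^\leftarrow)$ for every irreducible $Y\in\cC$ and every compatible field $\eta$ from $Y$ to $Y$.
\end{thm}

\begin{proof}
Let $t=m(\eta)$. By Lemma \ref{lem:bv} we have $t\in\cN(Y,Y)$ and
\[
\Psi(\eta^\to)=r_Y^*(\psi(t)\ot1)r_Y,\qquad\Psi(\eta^\leftarrow)=r_{\bar Y}^*(1\ot\psi(t))r_{\bar Y}.
\]
By Proposition \ref{prop:rigid} the operator $\psi(t)$ is a scalar, and both numbers are equal to it.
\end{proof}

\section{The normal subgroup theorem}\label{sec:NST}

We can now prove the first main result. In this section $G$ is allowed to have a finite centre.

\begin{thm}\label{thm:NST}
Let $G$ be a compact connected Lie group with simple Lie algebra of rank at least two, and let $0<q<1$. Let $\Phi\colon\Rep G_q\to\cD$ be a dominant, dimension-preserving unitary tensor functor into a rigid $\mathrm C^*$-tensor category. Then either $\Phi$ is an equivalence or $\Irr\cD$ is finite.
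\end{thm}

\begin{proof}
A full dominant functor is an equivalence, so assume that $\Phi$ is not full. By Frobenius reciprocity, $\cD(\one,\Phi U)\neq0$ for some non-trivial irreducible $U$.

\emph{Step 1: reduction to trivial centre.} Let $\cC$ be the subcategory of $\Rep G_q$ corresponding to the adjoint group of $G$. Since $d(\Phi U)=d(U)>1$, the object $\Phi U$ is reducible. So $\dim\cD(\one,\Phi(U\ot\bar U))>1$. As $U\ot\bar U\in\cC$, the restriction of $\Phi$ to $\cC$ is not full. There are finitely many objects $U_j$ such that each irreducible object of $\Rep G_q$ lies in some $U_j\ot X$ with $X\in\cC$. It therefore suffices to show that the subcategory generated by $\Phi(\cC)$ has finitely many simple objects. From now on $G$ has trivial centre.

\emph{Step 2: a non-free pair.} Let $\Hil=\Ind\one$, with the half-braiding induced by $\sigma=\id$. Its $G_q$-invariant vectors are the multiples of $\xi=\id_\one$, and $\xi$ is fixed. Put
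\[
\cA(V,V')=\cB(V,V')=\Ind\cD(\Phi V,\Phi V').
\]
By \eqref{eq:indtl}, the operation $\tl\,U$ corresponds to tensoring with $1_{\Phi U}$ on the right, so these families have the required stability properties. The vectors $s\xi$ with $s\in\cA(\one,W)$ are all the invariant vectors of $W\ot\Hil$. Hence $\Hil_\cA=\Hil_\cB=\Hil$. As $\Phi$ is not full, $G_q$ acts non-trivially on $\Hil$. So $(\cA,\cB)$ is non-free.

\emph{Step 3: amenability.} Write $I=\Irr\cD$. A function $g\in\ell^\infty(I)$ defines a natural endomorphism $(g_Z)$ of the identity functor of $\cD$, and hence the field $(\Ind g_{\Phi V})_V$. In this way $\Psi$ becomes a state on $\ell^\infty(I)$.

Fix an irreducible $Y\in\cC$ and put $N_{ZZ'}=\dim\cD(Z',Z\ot\Phi Y)$ for $Z,Z'\in I$. Given $h\in\ell^\infty(I\times I)$, let $h_Z$ be the endomorphism of $Z\ot\Phi Y$ which acts as $h(Z,Z')$ on the $Z'$-isotypic component. It extends to a natural family indexed by all objects $Z$ of $\cD$. The field $\eta_V=\Ind h_{\Phi V}$ is compatible: \eqref{eq:compat} holds by naturality in $\cD$, and \eqref{eq:R} is the interchange law for the tensor product in $\cD$.

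The fields $\eta^\to$ and $\eta^\leftarrow$ come from the functions
\[
h^\to(Z)=\sum_{Z'}h(Z,Z')\frac{N_{ZZ'}\,d(Z')}{d(Z)\,d(Y)},\qquad
h^\leftarrow(Z')=\sum_Zh(Z,Z')\frac{N_{ZZ'}\,d(Z)}{d(Z')\,d(Y)} .
\]
The first formula is the normalised trace of $h_Z$. For the second, note that $1_{Z'}\ot r_{\bar Y}$ has its range in the $Z'$-isotypic component of $Z'\ot\Phi\bar Y\ot\Phi Y$. There $h_{Z'\ot\Phi\bar Y}$ acts as $\sum_Zh(Z,Z')\,p_Z\ot1$, where $p_Z$ is the $Z$-isotypic projection of $Z'\ot\Phi\bar Y$. The normalised trace of $p_Z$ is $N_{ZZ'}d(Z)/(d(Z')d(Y))$.

By Theorem \ref{thm:mass}, $\Psi(h^\to)=\Psi(h^\leftarrow)$ for all $Y$ and $h$. Approximate $\Psi$ by finitely supported probability measures on $I$ and apply Day's convexity argument. This gives a net $(\mu_i)$ of such measures for which, for every $Y$,
\[
\sum_{Z,Z'}N_{ZZ'}\Bigl|\mu_i(Z)\frac{d(Z')}{d(Z)}-\mu_i(Z')\frac{d(Z)}{d(Z')}\Bigr|\longrightarrow0 .
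\]
Let $\Gamma_Y$ be the operator of right multiplication by $[\Phi Y]$ on $\ell^2(I)$. For $f\in\ell^2(I)$,
\begin{equation}\label{eq:energy}
2d(Y)\|f\|^2-2\operatorname{Re}\la f,\Gamma_Yf\ra=\sum_{Z,Z'}N_{ZZ'}\,d(Z)d(Z')\Bigl|\frac{f(Z)}{d(Z)}-\frac{f(Z')}{d(Z')}\Bigr|^2 .
\end{equation}
Since $|s-t|^2\le|s^2-t^2|$ for $s,t\ge0$, the right-hand side tends to zero along the unit vectors $f_i=\mu_i^{1/2}$. As $\|\Gamma_Y\|\le d(Y)$, we get $\|\Gamma_Yf_i-d(Y)f_i\|\to0$ for every $Y$.

\emph{Step 4: Property (T).} The left and right regular representations of the fusion algebra of $\cD$ are unitarily equivalent, via $Z\mapsto\bar Z$, after replacing $[U]$ by $[\bar U]$. Their restriction along $\Phi$ is the representation \eqref{eq:fusion} of the fusion algebra of $\cC$ given by the half-braiding on $\Ind Z_{\rm reg}$; see Subsection \ref{sub:ind}. By \ref{T1} there is a non-zero $f\in\ell^2(I)$ with $\Gamma_Yf=d(Y)f$ for all $Y$. By \eqref{eq:energy} and dominance, $f/d$ is constant on $I$. Hence $\sum_{Z\in I}d(Z)^2<\infty$, and $I$ is finite.
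\end{proof}

Recall that a \emph{quantum lattice of type $G$} is a unimodular discrete quantum group $\QG$ such that $\Rep\hQG$ is unitarily monoidally equivalent to $\Rep G_q$ for some $0<q<1$. The quotients of $\QG$ are, by definition, the duals of the closed quantum subgroups of $\hQG$.

\begin{cor}\label{cor:NST}
Let $G$ be as in Theorem \ref{thm:NST} and let $\QG$ be a quantum lattice of type $G$. Every proper quotient of $\QG$ is finite. Equivalently, every proper closed quantum subgroup of $\hQG$ is finite.
\end{cor}

\begin{proof}
Let $\mathbb H$ be a closed quantum subgroup of $\hQG$. The restriction functor $\Rep\hQG\to\Rep\mathbb H$ is dominant. Both compact quantum groups are of Kac type, so their intrinsic dimensions are the dimensions of the underlying spaces, and the functor preserves them. By Tannaka--Krein duality it is full only if $\mathbb H=\hQG$.
\end{proof}

It is known, as a consequence of Kuperberg's work \cite{Ku}, that the quantum automorphism group of the Higman--Sims graph is monoidally equivalent to $SO_q(5)$ for a suitable $0<q<1$. It is of Kac type, like every quantum permutation group. So its dual is a quantum lattice of type $SO(5)$, and all its proper closed quantum subgroups are finite.

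Each non-trivial irreducible $X\in\Rep G_q$ defines an extremal subfactor standard invariant $\mathcal P^X$ of index $d(X)^2$ and infinite depth. It consists of the endomorphism algebras of the alternating products $X\ot\bar X\ot X\ot\cdots$; see \cite{PV}.

\begin{cor}\label{cor:subfactor}
Let $G$ be as in Theorem \ref{thm:NST}, and let $\mathcal P$ be an extremal standard invariant of index $d(X)^2$ which contains $\mathcal P^X$. Then $\mathcal P=\mathcal P^X$ or $\mathcal P$ has finite depth. In particular $\mathcal P=\mathcal P^X$ if $d(X)^2$ is not an algebraic integer, which is the case for all but countably many $q$.
\end{cor}

\begin{proof}
The even part of $\mathcal P^X$ is generated by $X\ot\bar X$, so it is the category $\cC$ attached to the adjoint group. The inclusion induces a dominant unitary tensor functor from $\cC$ to the even part of $\mathcal P$. It preserves traces, because the indices agree and both invariants are extremal. So it preserves dimensions. If it is full, then $\mathcal P=\mathcal P^X$, since the spaces making up a standard invariant are the spaces of morphisms $\one\to(X\ot\bar X)^{\ot k}$ in its even part. Otherwise $\mathcal P$ has finite depth by Theorem \ref{thm:NST}. Its index is then the squared norm of a finite graph, hence an algebraic integer. Finally, $d(X)$ is a non-constant analytic function of $q$.
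\end{proof}

\begin{rem}
None of the hypotheses of Theorem \ref{thm:NST} can be dropped. In rank one, the restriction from the free orthogonal quantum group $O_N^+$ to $O_N$, for $N\ge3$, is a counterexample. For $q=1$ one may restrict to any infinite proper closed subgroup of $G$. The restriction from $G_q$ to $T$ is dominant and not full, and it does not preserve dimensions. For a product of two groups one may apply a fibre functor of Kac type to one factor only.
\end{rem}

\section{Character rigidity}\label{sec:char}

In this last section we classify the traces of quantum lattices. We apply Theorem \ref{thm:mass} to the conjugation representation on the GNS space of a trace.

\begin{thm}\label{thm:char}
Let $G$ be a compact connected simple Lie group with trivial centre and of rank at least two, and let $\QG$ be a quantum lattice of type $G$. Let $M$ be a finite factor with trace $\tau$, and let $\pi\colon\Pol(\hQG)\to M$ be a unital $*$-homomorphism with weakly dense range. Then either $M$ is finite-dimensional or $\tau\circ\pi$ is the Haar state.

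Equivalently, every extremal tracial state of $\mathrm C^u(\hQG)$ is either the normalised trace of a finite-dimensional representation or the Haar state.
\end{thm}

\begin{proof}
Let $\Phi$ be the fibre functor of $\hQG$, from $\cC$ to the category $\cD$ of finite-dimensional Hilbert spaces. It is dimension-preserving, because $\hQG$ is of Kac type. Assume that $\tau\circ\pi$ is not the Haar state.

\emph{Step 1: the half-braiding.} For $V\in\cC$ let $u_V=(u_{ij})\in\B(\Phi V)\ot M$ be the image under $\pi$ of the corresponding unitary representation of $\hQG$. The matrix $(u_{ij}^*)$ is also unitary, by the Kac property. Let $\Kil=L^2(M,\tau)$, with cyclic vector $\xi$, and let $\ell(z)$ and $\varrho(z)$ denote left and right multiplication by $z\in M$. Define unitaries on $\Phi V\ot\Kil$ by
\[
L_V=\sum_{i,j}e_{ij}\ot\ell(u_{ij}),\qquad R_V=\sum_{i,j}e_{ij}\ot\varrho(u_{ji}^*).
\]
Below, each of these operators acts on $\Kil$ and on the tensor factor named in its index. They are natural in $V$, and $L_{V\ot W}=L_VL_W$, $R_{V\ot W}=R_VR_W$. Moreover $L_V$ commutes with $R_W$ when they act on different tensor factors.

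It follows that $L_VR_V$, followed by the flip, defines natural and multiplicative unitaries $\sigma_V\colon\Phi V\ot\Kil\to\Kil\ot\Phi V$. Let $\Hil=\Ind\Kil$ and $c=\Ind\sigma$. The space of $G_q$-invariant vectors of $\Hil$ is $\Kil$. A vector $\zeta\in\Kil$ is fixed if and only if $R_V(x\ot\zeta)=L_V^*(x\ot\zeta)$ for all $V$ and $x$, that is, if and only if $\zeta$ is $M$-central. As $M$ is a factor, $(\Hil,c,\xi)$ is pointed.

We shall check identities before applying $\Ind$, and omit $\Ind$ from the notation. By \eqref{eq:indtl},
\[
t\tl U=R_U^*L_U^*\,t\,L_UR_U .
\]

\emph{Step 2: a non-free pair.} With $s$ ranging over $\B(\Phi V,\Phi V')$, put
\[
\cA(V,V')=\{R_{V'}^*(s\ot1)R_V\},\qquad\cB(V,V')=\{\sigma_{V'}^*(1\ot s)\sigma_V\}.
\]
The operator $L_U$ commutes with the elements of $\cA$, so
\begin{equation}\label{eq:Atl}
\bigl(R_{V'}^*(s\ot1)R_V\bigr)\tl U=R_{V'\ot U}^*(s\ot1_U\ot1)R_{V\ot U}.
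\end{equation}
Hence $\cA$ is stable under $\tl\,U$. The family $\cB$ is stable under adjoints, and under $S\mapsto1_U\ot S$ by multiplicativity of $\sigma$. Every operator $t\colon\Phi X\ot\Kil\to\Phi X'\ot\Kil$ satisfies \eqref{eq:R}, both sides being equal to $(1\ot\sigma_{V'}^*)(t\ot s)(1\ot\sigma_V)$.

The vectors $c_WS\xi$ with $S\in\cB(\one,W)$ are the elements $\xi\ot e$, for $e\in\Phi W$, regarded as invariant vectors of $\Hil\ot W=\Ind(\Kil\ot\Phi W)$. Hence $\Hil_\cB=\Ind(\CC\xi)$. Since $\xi$ is fixed, the projection $p$ onto this subspace commutes with $c$.

The vectors $S\xi$ with $S\in\cA(\one,W)$ are the elements $R_W^*(e\ot\xi)$, regarded as invariant vectors of $W\ot\Hil$. The operator $1\ot p$ maps such a vector to $(\id\ot\tau)(u_W)e\ot\xi$. As $\tau\circ\pi$ is not the Haar state, this is non-zero for some non-trivial irreducible $W$ and some $e$. The slices of a non-zero invariant vector of $W\ot\Hil$ span a copy of $\bar W$. So $G_q$ acts non-trivially on $p\Hil_\cA$, and $(\cA,\cB)$ is non-free.

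\emph{Step 3: an invariant state.} For $X\in\cC$ and $t\in\B(\Phi X\ot\Kil)$ define a field from $X$ to $X$ by
\[
\eta^t_V=R_{V\ot X}^*(1_V\ot t)R_{V\ot X}.
\]
It is compatible. Indeed, by \eqref{eq:Atl}, for $S=R_{W'}^*(s\ot1)R_W$ both sides of \eqref{eq:compat} are equal to $R_{V\ot W'\ot X}^*(1_V\ot s\ot t)R_{V\ot W\ot X}$. Taking $X=\one$, we obtain a state $\varphi(t)=\Psi(\eta^t)$ on $\B(\Kil)$.

Let $Y$ be irreducible and $t\in\B(\Phi Y\ot\Kil)$. By the Kac property, the vectors $\Phi(r_Y)$ and $\Phi(r_{\bar Y})$ induce the normalised trace $\tr$ on $\B(\Phi Y)$. Naturality of $R$ then gives
\[
(\eta^t)^\leftarrow=\eta^{(\tr\ot\id)(t)} .
\]
Next, $L_{\bar Y}$ commutes with $R_{V\ot Y}$, so
\[
\eta^t_V\tl\bar Y=R_{V\ot Y\ot\bar Y}^*\,\bigl(1_V\ot L_{\bar Y}^*\,t\,L_{\bar Y}\bigr)\,R_{V\ot Y\ot\bar Y}.
\]
Naturality of $L$ gives $L_YL_{\bar Y}r_Y=r_Y$, that is, $L_{\bar Y}r_Y=L_Y^*r_Y$. Therefore
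\[
(\eta^t)^\to=\eta^{(\tr\ot\id)(L_YtL_Y^*)} .
\]
Theorem \ref{thm:mass} now says that $(\tr\ot\varphi)(L_YtL_Y^*)=(\tr\ot\varphi)(t)$ for all $t$. Thus $L_Y$ lies in the centraliser of $\tr\ot\varphi$, and its entries $\ell(u_{ij})$ lie in the centraliser of $\varphi$. For $t\in\B(\Kil)$ we obtain
\[
\sum_k\varphi\bigl(\ell(u_{ki})^*\,t\,\ell(u_{kj})\bigr)=\sum_k\varphi\bigl(\ell(u_{kj}u_{ki}^*)\,t\bigr)=\delta_{ij}\,\varphi(t).
\]
The family $L=(L_Y)_Y$ is a unitary representation of $\QG$ on $\Kil$. We have just shown that $\varphi$ is invariant under the action $t\mapsto L^*(1\ot t)L$ of $\QG$ on $\B(\Kil)$.

\emph{Step 4: Property (T).} By \ref{T1} and \ref{T2}, $\QG$ has Property (T). By \ref{T3} the action has a normal invariant state. Its density matrix $h$ satisfies $\sum_k\ell(u_{kj})\,h\,\ell(u_{ki})^*=\delta_{ij}h$. With $n=\dim\Phi Y$, the Hilbert--Schmidt norms therefore satisfy
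\[
\sum_{j,k}\|\ell(u_{kj})h-h\ell(u_{kj})\|_2^2=n\Tr(h^2)+n\Tr(h^2)-2n\Tr(h^2)=0 .
\]
So the non-zero compact operator $h$ commutes with $\ell(M)$. An eigenspace of $h$ for a non-zero eigenvalue is a finite-dimensional normal $M$-module. As $M$ is a factor, it is finite-dimensional.

The last assertion of the theorem follows by applying the first to the GNS representation of an extremal trace.
\end{proof}

\begin{cor}
Let $\QG$ be as in Theorem \ref{thm:char}. Every unital $*$-homomorphism from $\Pol(\hQG)$ into a $\mathrm{II}_1$ factor $M$ with weakly dense range extends to an isomorphism $L^\infty(\hQG)\cong M$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:char} the trace of $M$ pulls back to the Haar state. The claim follows from the uniqueness of the GNS representation.
\end{proof}

This applies in particular to the quantum automorphism group of the Higman--Sims graph.

\end{document}
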